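\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fU}{\mathfrak U}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\red}{\mathrm{red}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Bun}{\operatorname{Bun}}
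\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ml}{\operatorname{ml}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}

\title{Fourier transform for quantized Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The subject of this paper is quantum geometric Langlands duality for $GL_n$ with tame ramification. Its abelian prototype is a theorem of Polishchuk and Rothstein [PR]: a ring of twisted differential operators ({\it tdo}) with non-degenerate class $\mu$ on an abelian variety has the same derived category of modules as a tdo with class $-\mu^{-1}$ on the dual variety. They also microlocalized this equivalence, and conjectured that its microlocal form persists for other dual integrable systems, in particular for Hitchin systems. We prove this for the parabolic Hitchin system of $GL_n$, over the whole Hitchin base, and deduce a duality for twisted $D$-modules at every nonzero level.

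Let $X$ be a smooth projective complex curve of genus $g$ with $m\ge1$ marked points. Let $\Bun$ be the stack of bundles of rank $n\ge 2$ with complete flags at these points. We assume throughout that
$$(n-1)(2g-2+m)\ge4,$$
which leaves out eleven of the triples $(n,g,m)$ with $2g-2+m>0$. A level $\kappa\in\C$ and exponents $\lambda=(\lambda_{x,i})\in\C^{nm}$ determine a tdo on $\Bun$, normalized so that $\kappa=0$ is the critical level. Let $D_{\kappa,\lambda}(\Bun)$ be the full derived category of its modules. Our main result, Theorem \ref{main}, is an equivalence
$$D_{\kappa,\lambda}(\Bun)\simeq D_{-1/\kappa,\,\lambda/\kappa}(\Bun)$$
for {\it every} $\kappa\neq0$, rational or not, and every $\lambda$ outside an explicit countable union of hyperplanes. It is deduced from Theorem \ref{micro}, which gives the same duality for the microlocalized tdo's on the moduli space of stable Higgs bundles, with no genericity condition on $\lambda$. The kernel is a quantization of the Poincar\'e bundle.

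The quantum Langlands conjecture is due to Drinfeld and Stoyanovsky [St]; for its ramified form see [GW]. Its unramified classical limit is the theorem of Gaitsgory, Raskin and their collaborators [GR]. The unramified conjecture at irrational level was recently proved for all simple groups in [O], by Whittaker methods. In characteristic $p$, Travkin [Tr] proved an unramified quantum duality, and Shen [Sh] a tamely ramified classical one, over open parts of the Hitchin base. Formal quantizations of the Fourier transform along smooth fibres were studied in [A1] and [ABP]. As far as we know, in characteristic zero the ramified de Rham equivalence was not known in this generality at any level, and equivalences of the full categories at arbitrary rational levels were not known with or without ramification. We use none of the results just listed.

The difficulty lies in the singular fibres. We take as input the autoduality of compactified Jacobians of reduced planar curves, due to Arinkin [A2] and to Melo, Rapagnetta and Viviani [MRV2]; see [T2] for recent extensions. In section \ref{higgs} we show that it applies outside a subset of codimension four in the Hitchin base. In section \ref{deform} we quantize the Poincar\'e sheaf there and extend it coherently across this subset. We never analyze the extension. Instead we show in section \ref{small} that for irrational $\kappa$ and general $\lambda$ a bimodule cannot be supported over a proper closed subset of the base. This forces the extended kernel to be invertible. At rational levels that principle fails. We reach them in section \ref{equiv} by means of Mukai's relation $S=TSTST$, which trades a level for two levels of greater height. Section \ref{dmod} returns to $D$-modules on $\Bun$.

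We do not treat other groups, or the full categories at resonant $\lambda$. Nor do we compare our functor with the localization and Whittaker functors.

\begin{notation}
We work over $\C$. The marked points form a reduced divisor $D$, and $K$ is the canonical bundle of $X$. Put $e=2g-2+m$ and $N=n^2(g-1)+mn(n-1)/2+1$. For $\lambda\in\C^{nm}$ let $|\lambda|=\sum\lambda_{x,i}$. Put $\ft=\{\lambda:|\lambda|=0\}$, $\ft_\Z=\ft\cap\Z^{nm}$, and $\rho_{x,i}=(n+1)/2-i$. The group $W=(S_n)^m$ permutes the exponents at each point.
\end{notation}

\section{Parabolic Higgs bundles and the Poincar\'e sheaf}\label{higgs}

\subsection{}
We write the flag at $x\in D$ as a chain $E=E_x^0\supset\dots\supset E_x^n=E(-x)$. Put $\ell_{x,i}=E_x^{i-1}/E_x^i$ and $\cO(\lambda)=\bigotimes\ell_{x,i}^{\lambda_{x,i}}$. Fix a theta characteristic and define a $\Q$-line bundle
$$\cL=\det R\Gamma(X,E\otimes K^{n/2})^{-1}\otimes\bigotimes_{x\in D}(\det E|_x)^{-(n-1)/2}.$$
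For $\nu\in\rho+\ft_\Z$ the product $\cL^{\pm1}\otimes\cO(\nu)$ is a line bundle. Scalars act on $\cL$ with weight $-\delta$, where $\delta=\chi(E)+N-1$. The components of $\Bun$ are the substacks $\Bun^\delta$.

Let $\fX$ classify points of $\Bun^0$ together with a trivialization of one chosen line $\ell_{x,i}$. It is smooth of dimension $N$, and $\Bun^0=\fX\times B\Gm$. Both $\cL$ and $\cO(\lambda)$, $\lambda\in\ft$, come from $\fX$. Put $\theta=c_1(\cL)$, and write $\lambda$ also for $c_1(\cO(\lambda))$.

A Higgs field is a map $\phi:E\to E\otimes K(D)$ whose residues preserve the flags. The eigenvalues of the residues on the lines $\ell_{x,i}$ form a point of $\ft$. Fix generic parabolic weights, and let $M$ be the moduli space of stable Higgs bundles with $\delta=0$. The following facts are standard; for the construction see [Y].

The map $M\to\ft$ is smooth, with symplectic fibres of dimension $2N$, and its zero fibre $M_0$ is open in $T^*\fX$. The characteristic polynomial and the eigenvalues define a projective map
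$$h:M\to B\simeq B_0\times\ft,\qquad B_0=\bigoplus_{i=1}^nH^0(K^i((i-1)D)),\qquad \dim B_0=N.$$
The determinant polarization is a relatively ample class $u\in\theta+\ft_\Q$. Rescaling $\phi$ gives a $\Gm$-action. The coordinates on $B$ have positive weights, and those on $\ft$ have weight one, as does the symplectic form $\omega$. We denote the Poisson bivector by $\pi$.

A point $b\in B$ defines a spectral curve $C_b$ of arithmetic genus $N$ in the total space of $K(D)$. A dimension count shows that the polynomials with factors of degrees $n_1$ and $n_2=n-n_1$ have codimension $n_1n_2e\ge4$ in $B$, and codimension $n_1n_2e-1$ in $B_0$.

\begin{Lem}\label{good}
The map $h$ is flat. The stack $T^*\fX$ is a local complete intersection of dimension $2N$, and $T^*\fX\setminus M_0$ has codimension at least $2$.
\end{Lem}

\begin{proof}
We follow [Gi]. A nilpotent Higgs field is strictly triangular for some complete flag of subbundles. Hence it is conormal to the map to $\fX$ from the smooth stack of bundles with such a flag, in fixed position relative to the flags at $D$. So the nilpotent cone is a countable union of isotropic subsets, and has dimension at most $N$. By contraction, all fibres of $h$ and of $T^*\fX\to B_0$ have dimension at most $N$. This gives the first two claims. The spectral curve of an unstable Higgs bundle is not integral, which gives the last.
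\end{proof}

\subsection{}
We now use the familiar blow-up description of parabolic structures (cf. [DDP]). Near $x\in D$, with local coordinate $t$ and fibre coordinate $y$, the curve $C_b$ has an equation
$$\prod_i(y-\lambda_{x,i})=t\,r(t,y).$$
In the total space of $K(D)$, blow up successively the points $y=\lambda_{x,1},\dots,y=\lambda_{x,n}$ on the strict transform of the fibre over $x$, and then delete this strict transform. Doing so for all $x$ gives a smooth family of surfaces $\Sigma\to\ft$. Near $x$ it is the simultaneous resolution of the surfaces $tv=\prod_i(y-\lambda_{x,i})$. The equation $v=r(t,y)$ defines a flat family of connected, locally planar projective curves $\tilde C_b\subset\Sigma$. The fibres of $\sigma:\tilde C_b\to C_b$ are points or chains of $(-2)$-curves. We call the latter curves {\it exceptional}.

We define open sets $B^\sm\subset B^\reg\subset B^\red$ as follows. Over $B^\sm$ the curve $C_b$ is smooth. Over $B^\reg$ it is integral, and smooth above $D$. Over $B^\red$ it is integral and $\tilde C_b$ is reduced. We use the same superscripts for preimages of these sets.

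\begin{Lem}\label{codim}
The complement of $B^\red$ has codimension at least $4$, and that of $B^\reg$ at least $2$. The set $B^\sm$ meets $B_0$.
\end{Lem}

\begin{proof}
Non-integral curves occur in codimension at least $4$. The last coefficient of the characteristic polynomial can be changed by any section of $K^n((n-1)D)$, a line bundle of degree at least $2g+2$. So we can add arbitrary constants to $r(0,y)$ and $\partial_tr(0,y)$. With Bertini's theorem this proves the last claim.

Suppose that exactly $k\ge2$ of the $\lambda_{x,i}$ equal $y_0$, which is a condition of codimension $k-1$. The curve $C_b$ is singular at $(0,y_0)$ precisely when $r(0,y_0)=0$. This proves the claim about $B^\reg$. Along the $j$-th exceptional curve over such a point, $t$, $y-y_0$ and $v$ vanish to orders $j$, $1$ and $k-j$. For $k=2$ it follows that $v-r$ vanishes to order one. For $k=3$ the same holds unless $dr(0,y_0)=0$, which happens in codimension at least $2+2$. For $k\ge4$ we are already in codimension at least $3+1$.
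\end{proof}

Let $\mathcal E_{x,i}\subset\Sigma$ be the total transform of the $i$-th point blown up over $x$. Put $\cN_{x,i}=\cO(-\mathcal E_{x,1}-\dots-\mathcal E_{x,i})$. This line bundle is generated by sections relative to $\sigma$, and its total degree on an exceptional chain is $0$ or $1$. Moreover $\cN_{x,n}$ is the pullback of $\cO(-x)$.

Let $q$ be the polarization of the curves $\tilde C_b$ given by the degrees of $\bigotimes\cN_{x,i}^{-\epsilon}$, with $\epsilon>0$ small and rational, corrected by a class from $X$ so that its total degree is $1-N$. Over $B^\red$ we have $-1<q_\Gamma<0$ for every exceptional subcurve $\Gamma$. Every proper subcurve is exceptional or has exceptional complement, so $q$ is general. Let $\bar J\to B^\red$ be the associated fine compactified Jacobian. It classifies torsion-free sheaves $F$ of rank one and degree zero such that $\chi(F_\Gamma)>q_\Gamma$ for the torsion-free quotient $F_\Gamma$ on each proper subcurve. It is proper and flat, with reduced fibres of dimension $N$ ([E], [MRV1]).

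\begin{Prop}\label{jac}
One has $M^\red\simeq\bar J$.
\end{Prop}

\begin{proof}
Let $F$ be a point of $\bar J$. By stability, a nonzero quotient of $F$ supported on exceptional curves has $\chi\ge0$, and a nonzero subsheaf supported there has $\chi\le-1$.

If $R^1\sigma_*F\neq0$, then $F$ has a nonzero map to the dualizing sheaf of an exceptional chain. The image has $h^0=0$ and $h^1>0$, which is impossible. Therefore $R^1\sigma_*(F\otimes\cN_{x,i})=0$ for all $i$. A torsion section of $\sigma_*(F\otimes\cN_{x,i})$ would give a subsheaf $\cO_\Gamma\otimes\cN_{x,i}^{-1}\subset F$ with $\Gamma$ connected and exceptional. This subsheaf has $\chi\ge0$, which is again impossible.

Thus the direct images on $X$ of $F$ and of the $F\otimes\cN_{x,i}$ are vector bundles, and they commute with base change. They are nested and their degrees drop by one, so they define a point of $\Bun^0$. Multiplication by $y$ is a Higgs field with eigenvalues $\lambda_{x,i}$. It is stable because $C_b$ is integral.

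We obtain a morphism $\bar J\to M^\red$. Over $B^\reg$ we have $\tilde C_b=C_b$, the residues are regular, and the morphism is the usual spectral isomorphism. So it is birational, with exceptional locus of codimension at least $2$ in the integral space $\bar J$. Since $M$ is smooth, purity shows that this locus is empty. The morphism is proper, so it is an isomorphism.
\end{proof}

\subsection{}\label{poinc}
Put $Y=M\times_BM$ and $Z=M\times_\ft M$. We use the following result of [MRV2, Theorems A and 4.6], in its version for families, which is obtained by base change from the semiuniversal deformation (loc.\ cit., 1.3).

{\it For a family of connected reduced planar curves, the Poincar\'e bundle extends to a maximal Cohen--Macaulay sheaf $P$ on the fibre square of a fine compactified Jacobian, flat over both factors. The convolution of $P$ and $P^\vee$, in either order, is a line bundle on the diagonal placed in degree $N$.}

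By Proposition \ref{jac} we get such a sheaf on $Y^\red$. In degree zero it is canonical, hence $\Gm$-equivariant. Over $B^\reg$ a Higgs bundle is determined by its spectral sheaf and the ordering of the eigenvalues. Hence $W$ acts on $M^\reg$, preserving $\pi$, $\cL$ and $P$. It permutes the classes $c_1(\ell_{x,i})$, because the lines are permuted away from the principal divisors $\lambda_{x,i}=\lambda_{x,j}$.

\begin{Lem}\label{weights}
\begin{enumerate}
\item The groups $H^q(M,\Omega^p_{M/\ft})$ have no negative weights. Their parts of weight zero are the Hodge components $H^{p,q}(M_0)$.
\item If $A\subset M_0$ is a smooth fibre over $B^\sm$, the kernel of $H^2(M_0)\to H^2(A)$ consists of the classes $\mu\in\ft$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The weights are bounded below, since $h$ is proper. The Koszul complex of the coordinates on $\ft$ then reduces the claim to $M_0$. Stratify $M_0$ by the attracting sets of the fixed components $F$. Let $V$ be the normal bundle to such a stratum along $F$, and $c$ its rank. The local cohomology of $\Omega^p$ along the stratum is filtered by the cohomology on $F$ of
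$$\Omega^p|_F\otimes\det V\otimes\Sym V\otimes\Sym V',$$
shifted by $c$, where $V'$ is the conormal bundle of $F$ in the stratum. Both $V$ and $V'$ have positive weights, and the negative part of $\Omega^1|_F$ is $V^\vee$. So there are no negative weights, and weight zero contributes $H^{q-c}(F,\Omega^{p-c}_F)$. The weight zero part of the de Rham complex computes $H^*(M_0)$. This is pure and equal to $\bigoplus_F H^{*-2c}(F)(-c)$, by the Bia\l ynicki-Birula decomposition. Comparing dimensions gives the claim.

(2) By [LL], the ring $H^*(M_0)$ is generated by the classes $c_1(\ell_{x,i})$ and the K\"unneth components of the Chern classes of the universal bundle. So $H^2(M_0)$ is spanned by $\ft$, $\theta$ and $\det^*H^2(\Pic X)$. The classes in $\ft$ vanish on $A$. The space $\C\theta\oplus H^2(\Pic X)$ injects into $H^2(A)$, because $\theta$ is ample and the norm map to a component of $\Pic X$ is surjective with fibres of positive dimension.
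\end{proof}

\section{Microlocalization}\label{mic}

\subsection{}
All quantizations below are graded. They are sheaves of flat graded $\C[\hbar]$-algebras on the $\Gm$-stable open sets, with $\deg\hbar=1$, complete in each degree and equal to $\cO$ modulo $\hbar$. Modules are graded as well. A complete module is coherent when its reduction is coherent. Convolution of coherent kernels whose supports are proper over the factors is coherent and associative, and commutes with reduction modulo $\hbar$ and with specialization of parameters [KS, Chapter 3].

Choose a quasi-compact open $\fU\subset\fX$ containing the image of $M$. Choose a basis of $H^0(E(kx))$ for large $k$, and trivialize the lines $\ell_{x,i}$ and $\cL^2$. This presents $\fU$ as $[U/H]$, with $U$ a smooth quasi-projective variety and $H$ the product of a general linear group and a torus. A pair $c=(\kappa,\lambda)\in\C\times\ft$ defines a character of the Lie algebra $\mathfrak h$. Modules on $\fU$ twisted by $K_\fX^{1/2}\otimes\cL^\kappa\otimes\cO(\lambda)$ are $(H,c)$-equivariant modules over differential operators on half-densities on $U$.

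Microlocalize the Rees algebra of these operators on $T^*U$, restrict to the stable locus, and perform Hamiltonian reduction at $c$. The result is a quantization $\cW_c$ of $M_0$. Setting $\hbar=1$ in it gives the microlocalized tdo.

\begin{Def}
We denote by $\cC(\kappa,\lambda)$ the bounded derived category of coherent $\cW_{(\kappa,\lambda)}$-modules modulo $\hbar$-torsion.
\end{Def}

If we leave the moment map in the directions of $\ft$ free, the same reduction gives a quantization of $M$ over $\ft$, which depends on $\kappa$. For $a\ne0$, let $\cW(a,b)$ be this quantization with $\kappa=b/a$ and with $\hbar$ replaced by $a\hbar$. The coordinates on $\ft$ are central in it. Equating them to those of $\hbar\lambda$ gives $\cW_{(b/a,\lambda/a)}$. Accordingly we put
$$\cC(a,b,\lambda)=\cC(b/a,\lambda/a).$$
Tensoring with the line bundle $\cL^\eta\otimes\cO(\nu)$ gives equivalences
\begin{equation}\label{T}
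T^\eta_\nu:\cC(a,b,\lambda)\simeq\cC(a,b+\eta a,\lambda+a\nu),\qquad \eta=\pm1,\quad \nu\in\rho+\ft_\Z.
\end{equation}

\subsection{}\label{period}
We need two invariants of these algebras. Transposition of operators on half-densities is an anti-automorphism of $\cW(a,0)$ that sends $\hbar$ to $-\hbar$. Passing to $\cW(a,b)$ changes the gluing by conjugation with powers of the transition functions of $\cL$. So the class of $\cW(a,b)/\hbar^2$ in
$$\HH^2(M/\ft)=H^0(\Lambda^2T_{M/\ft})\oplus H^1(T_{M/\ft})\oplus H^2(\cO)$$
is a linear combination of $\pi$ and $\pi(\theta)$. In particular it is $W$-invariant on $M^\reg$.

Next, a quantization of a symplectic variety has a period $[\omega]+\hbar\omega_1+\cdots$ ([BK]). For $\cW_c$ the class $\omega_1$ is $\kappa\theta+\lambda$, and for $\cW(a,b)$ on a fibre of $M\to\ft$ it is $(b/a)\theta$. Indeed, it vanishes for zero twist, by transposition. Twisting by a line bundle changes it by the first Chern class, by [BGKP, Theorem 1.1.4] applied to the diagonal. Finally it depends polynomially on the twist. These formulas hold up to one universal sign, which will play no role. On $M_0$ the form $\omega$ is exact, and the higher terms of the period vanish by homogeneity.

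\section{Deformation of the Poincar\'e sheaf}\label{deform}

\subsection{}
Let $A$ be a fibre of $h$ over $B^\sm$. It is a Jacobian with principal polarization $\theta$. Put $\wp=\mathrm{add}^*\theta-\theta_1-\theta_2\in H^2(A\times A)$. For $s=\pm1$, let $P_s$ be the one of the sheaves $P$, $P^\vee$ whose first Chern class on $A\times A$ is $s\wp$.

\begin{Thm}\label{quant}
Let $ab\neq0$ and $(a',b')=s(-b,a)$. Then $P_s$ deforms to a flat graded module $\cK^\red$ over the quantization $\cW(a',b')\boxtimes_\ft\cW(a,b)^{op}$ of $Z^\red$. The deformation can be chosen to depend algebraically on $a$ and $b$.
\end{Thm}

\begin{proof}
The obstruction $o_k$ to extending a flat deformation from order $k-1$ to order $k$ lies in the part of weight $-k$ of $\Ext^2_{Z^\red}(P_s,P_s)$. Since $P_s$ is an invertible kernel, this group is $\HH^2(M^\red/\ft)$. By Lemma \ref{codim} it equals $\HH^2(M/\ft)$. The form $\omega$ has weight one, so
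$$\HH^2(M/\ft)_{-k}=H^0(\Omega^2_{M/\ft})_{2-k}\oplus H^1(\Omega^1_{M/\ft})_{1-k}\oplus H^2(\cO)_{-k}.$$
By Lemma \ref{weights}, $o_k=0$ for $k\ge3$. Also $o_2$ is a bivector corresponding to a class in $H^{2,0}(M_0)$, and $o_1=(\beta,\gamma)$ with $\beta$ a bivector of weight $-1$ and $\gamma\in H^{1,1}(M_0)$. Over the ring $\C[a^{\pm1},b^{\pm1}]$ the obstruction groups are obtained by extension of scalars. It therefore suffices to show, for fixed $a$ and $b$, that $o_1=0$ and that $o_2=0$ for every first order deformation.

{\it Step 1: smooth fibres.} Work over an affine open subset of $B^\sm$ that meets $B_0$. There $P_s$ is a line bundle on the smooth coisotropic subvariety $Y\subset Z$, with normal bundle $V=h^*T_{B/\ft}$. The local-to-global spectral sequence filters $\Ext^2$, with graded pieces coming from $H^0(\Lambda^2V)$, $H^1(V)$ and $H^2(\cO_Y)$.

Let $J$ be the preimage of the ideal of $Y$ in the quantized algebra. A first order deformation of $P_s$ exists locally. It gives operators $\nabla_f=\hbar^{-1}f$ on $P_s$, for $f\in J$, that is, a twisted connection along the null foliation $\cF$. The image of $o_1$ in $H^1(V)$ is the obstruction to the global existence of such a connection. The image of $o_2$ in $H^0(\Lambda^2V)$ is its curvature, obtained by lifting the Koszul relations (cf. [BGP]).

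Both classes can be computed on the fibres $A\times A$. Let $I\supset J$ be the preimage of the ideal of such a fibre. The fibre is Lagrangian, so $I/I^2$ is a Picard algebroid on it. The class of this algebroid is the restriction of $\omega_1$ ([BGKP, 1.1]), which is $(b'/a')\theta_1-(b/a)\theta_2$ by \ref{period}. Its restriction to $\cF$ is $J/(JI+IJ)$. Since $\cF$ is tangent to the fibre, $\nabla$ induces an action of this restriction on $P_s|_{A\times A}$. Such actions are the $\cO$-linear splittings, along $\cF$, of the Picard algebroid given by the constant $(1,1)$-form
$$\zeta=s\wp-(b'/a')\theta_1+(b/a)\theta_2.$$

The foliation is spanned by the Hamiltonian fields of the functions $f_1-f_2$, $f\in\cO(B)$. So it consists of the constant vectors $(a'v,av)$. The contraction of $\zeta$ with such a vector is
$$(sa-b')\,\iota_v\theta_1+(sa'+b)\,\iota_v\theta_2=0.$$
(The opposite sign convention in \ref{period} would only interchange $P$ and $P^\vee$.) Hence the constant fields along $\cF$ lift to commuting sections of the algebroid, and there is a flat splitting. Any other splitting differs from it by a constant section of $\cF^*$, so it is flat too. We conclude that $o_1$ comes from $H^2(\cO_Y)$, and that the image of $o_2$ in $H^0(\Lambda^2V)$ is zero.

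{\it Step 2: the global classes.} Convolution with $P_s$ is linear over $B$. It therefore identifies the filtration of Step 1 with the filtration of $\HH^2(M/\ft)$ induced by $T_{M/B}\subset T_{M/\ft}$. Under $\omega$ the subbundle $T_{M/B}$ corresponds to $h^*\Omega^1_{B/\ft}$. So the two-form $o_2$ vanishes on the smooth fibres, and $o_2=0$ by Lemma \ref{weights}(2). Likewise $\gamma$ vanishes on the smooth fibres, and $\beta$ is tangent to them.

Write $\beta=\sum c_{ij}\xi_i\wedge\xi_j$, where the $\xi_i$ are the Hamiltonian fields of the coordinates on $B_0$, and the $c_{ij}$ are rational functions on $B$. The fibres over $B^\red$ are reduced, so the $\xi_i$ are independent at their general points. Hence the $c_{ij}$ are polynomials. Each $\xi_i$ has non-negative weight and $\beta$ has weight $-1$, so $\beta=0$.

By Lemma \ref{weights}, $\gamma$ is the class of some $\mu\in\ft$. The obstruction $o_1$ is the difference between the class of one first order deformation and the transform of the class of the other [T1]. By \ref{poinc} and \ref{period} it is $W$-invariant on $M^\reg$. Restriction to $M^\reg$ is injective on $H^1(\Omega^1_{M/\ft})$, by Lemma \ref{codim}. So we may replace $\mu$ by its average over $W$. This average is $\sum_x\alpha_xc_1(\det E|_x)$ with $\sum\alpha_x=0$. It vanishes because $c_1(\det E|_x)$ does not depend on $x$.
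\end{proof}

\subsection{}
Let $j:Z^\red\to Z$ be the inclusion. The following is an elementary algebraic counterpart of the extension theorem of [KV]. Its proof also works over the ring of parameters.

\begin{Prop}\label{extend}
The module $\cK=j_*\cK^\red$ is coherent and supported on $Y$.
\end{Prop}

\begin{proof}
The sheaf $P_s$ is maximal Cohen--Macaulay on $Y^\red$, whose complement has codimension at least $3$ in $Y$. By Grothendieck's finiteness theorem [SGA2, VIII], $j_*P_s$ and $R^1j_*P_s$ are coherent.

Fix a stable affine open subset of $Z$, and take cohomology on its intersection with $Z^\red$. The connecting maps $\partial_k:H^0(\cK^\red/\hbar^k)\to H^1(P_s)$ are module maps, and $\partial_{k+1}(\hbar f)=\partial_kf$. So their images increase, and they stabilize at some $k_0$. For $k>k_0$ and a section $f$ modulo $\hbar^k$, write $\partial_kf=\partial_{k_0}f'$. Then $f-\hbar^{k-k_0}f'$ lifts modulo $\hbar^{k+1}$. Iterating, we see that $\cK/\hbar$ is the image of $j_*(\cK^\red/\hbar^{k_0+1})$ in $j_*P_s$, which is coherent. Since $\cK$ is complete, it is coherent.
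\end{proof}

\section{Bimodules with small support}\label{small}

We use the Riemann--Roch theorem of Bressler, Nest and Tsygan [BNT] in the following form.

{\it Let a symplectic variety of complex dimension $2d$ have a quantization with period $\hbar c$. Let $Q$ be a coherent module without $\hbar$-torsion, and $\Gamma$ the support of $Q/\hbar$. Then
$$\ch(Q/\hbar)\cdot\hat A\cdot e^{\pm c}\in H^*_\Gamma$$
vanishes in degrees greater than $2d$.}

Here $\hat A$ is a rational characteristic class with constant term $1$, and the sign is universal. Indeed, their theorem is an identity of morphisms of sheaves, so it holds with supports. It identifies the displayed class with the Chern character of the analytification of $Q[\hbar^{-1}]$ in negative cyclic homology. That homology is $\prod_{i\ge0}H^{2d-2i}_\Gamma$, with coefficients in $\C((\hbar))$. This consequence is the subject of [BG]; see also [Ba].

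\begin{Prop}\label{simple}
Let $c=(\kappa,\lambda)$, with $\kappa\notin\Q$ and with the coordinates of $\lambda\in\ft$ algebraically independent over $\Q(\kappa)$. Let $Q$ be a coherent $\cW_c\boxtimes\cW_c^{op}$-module without $\hbar$-torsion, whose support $\Gamma$ lies in $M_0\times_{B_0}M_0$. If $\Gamma$ does not map onto $B_0$, then $Q=0$.
\end{Prop}

\begin{proof}
Suppose that $Q\neq0$. Let $b$ be a general point of a component of the image of $\Gamma$, and let $z<N$ be the dimension of this component. Near $b$ the map from $\Gamma$ to its image is a proper, topologically trivial fibration. Identify $H^*_\Gamma$ with the Borel--Moore homology of $\Gamma$, and restrict the class $\ch(Q/\hbar)\hat A$ to the fibre $\Gamma_b$. We get a class $v\in H_*(\Gamma_b,\Q)$ whose top component is a nonzero effective cycle. Define a polynomial with rational coefficients by
$$p(c_1,c_2)=\int v\cdot\exp(\mathrm{pr}_1^*c_1+\mathrm{pr}_2^*c_2),\qquad c_1,c_2\in\C\theta\oplus\ft.$$
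The fibres of $h$ have dimension $N$, so $p$ has degree at most $N$ in each of $c_1$ and $c_2$.

The period of $\cW_c\boxtimes\cW_c^{op}$ is $\hbar(c,-c)$, and $M_0\times M_0$ has dimension $4N$. Changing the signs of both arguments of $p$ if necessary, the theorem above says that $v\cdot\exp(\mathrm{pr}_1^*c-\mathrm{pr}_2^*c)$ has no component in $H_{2i}(\Gamma_b)$ for $i+z<2N$. In particular it has none for $i\le N$. This means that $p$ vanishes to order at least $N+1$ at $(c,-c)$.

The set of all $c'$ such that $p$ vanishes to this order at $(c',-c')$ is closed and defined over $\Q$. By the hypothesis on $c$, it contains $\kappa'\theta+\ft$ for some $\kappa'\neq\kappa$. So it contains $c+ru$, where $u$ is the ample class and $r=\kappa'-\kappa\neq0$.

Now $f(t_1,t_2)=p(c+t_1u,-c+t_2u)$ has bidegree at most $(N,N)$. It vanishes to order at least $N+1$ at both $(0,0)$ and $(r,-r)$. An irreducible curve of bidegree $(1,1)$ through these two points has intersection number $2N$ with a curve of bidegree $(N,N)$. Hence $f$ vanishes on every such curve, and so $f=0$. But the leading coefficient of $f(t,t)$ is the volume of a nonzero effective cycle with respect to an ample class. This is a contradiction.
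\end{proof}

\section{Equivalences of categories of microlocal modules}\label{equiv}

\subsection{}
\begin{Def}
An equivalence between two of the categories $\cC(\kappa,\lambda)$ is a {\it Fourier transform} if it is convolution with a coherent complex having the following properties. The complex is supported on $M_0\times_{B_0}M_0$. Over $B^\sm$ its reduction modulo $\hbar$ is a shifted line bundle on this fibre product, with class $\pm\wp$ on the fibres.
\end{Def}

Call a pair $(\kappa,\lambda)$ {\it good} if Fourier transforms $\cC(\kappa,\lambda)\to\cC(-1/\kappa,\pm\lambda/\kappa)$ exist for both signs. In homogeneous terms these are functors
$$S^{\pm}:\cC(a,b,\lambda)\to\cC(\pm b,\mp a,\lambda).$$

\begin{Prop}\label{generic}
Let $\mathfrak a$ be either $\C^*\times\ft$, or $\{\kappa\}\times\ft$ with $\kappa\notin\Q$. Then the good points contain a dense Zariski open subset of $\mathfrak a$.
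\end{Prop}

\begin{proof}
Fix $s=\pm1$, take $(a,b)=(1,\kappa)$, and let $\kappa$ vary as it does in $\mathfrak a$. Theorem \ref{quant} and Proposition \ref{extend} give a kernel $\cK$ from $\cW(a,b)$ to $\cW(a',b')$. Applied to $(a',b')$ and $-s$, they give a kernel $\cK'$ in the opposite direction.

The convolution $G=\cK'\circ\cK$ is a bounded coherent complex supported on $Y$. By \ref{poinc}, over $B^\red$ it is a flat deformation of a line bundle on the diagonal, placed in degree $N$. Let $\mathcal J$ be the direct image of this deformation under $j$. A line bundle on $M^\red$ extends to $M$ and has $R^1j_*=0$, by Lemma \ref{codim}. So $\mathcal J$ is a flat deformation of a line bundle on the whole diagonal, that is, an invertible bimodule. The natural maps
$$G\longleftarrow\tau_{\le N}G\longrightarrow H^N(G)[-N]\longrightarrow\mathcal J[-N]$$
have coherent cones supported over $B\setminus B^\red$.

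Equate the central coordinates on $\ft$ to those of $\hbar\lambda$, in the derived sense, treating $\lambda$ as a new variable of degree zero. This gives complexes on $M_0\times M_0\times\mathfrak a$. Let $Q$ be one of the finitely many cohomology modules of the three cones, divided by its $\hbar$-torsion. It is supported over $B_0\setminus B^\red$, which is a proper closed subset of $B_0$.

Over a dense open subset of $\mathfrak a$ the sheaf $Q/\hbar$ is flat. There the fibre $Q_c$ has no $\hbar$-torsion and reduces to $(Q/\hbar)_c$. For very general $c$, Proposition \ref{simple} gives $Q_c=0$. The image of the support of $Q$ in $\mathfrak a$ is constructible, so $Q$ vanishes over a dense open subset. At the points $c$ of such a subset, $\cK'_c\circ\cK_c\simeq\mathcal J_c[-N]$ modulo $\hbar$-torsion.

The dual parameter of a very general $c$ also satisfies the hypothesis of Proposition \ref{simple}. So the same argument applies to $\cK\circ\cK'$. Hence $\cK_c$ is invertible for $c$ in a dense open subset. It is a Fourier transform because $P_s$ is flat over $B$.
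\end{proof}

\subsection{}
To reach the remaining parameters we use the relation between the Fourier transform and a principal polarization found by Mukai [M]. For the groupoid of dualities generated by such functors, see [FG].

\begin{Lem}\label{triangle}
Let $\eta=\pm1$ and $\kappa\neq0,-\eta$. Suppose that at each of the levels $\kappa+\eta$ and $\kappa/(1+\eta\kappa)$ the good exponents contain a dense open subset of $\ft$. Then $(\kappa,\lambda)$ is good for every $\lambda\in\ft$.
\end{Lem}

\begin{proof}
Put $(a,b)=(1,\kappa)$. The set $\rho+\ft_\Z$ is Zariski dense in $\ft$ and stable under negation. For $\nu$ in it, consider the chain
\begin{align*}
\cC(a,b,\lambda)&\xrightarrow{\ T^\eta_\nu\ }\cC(a,\,b+\eta a,\,\lambda+a\nu)
\xrightarrow{\ S^+\ }\cC(b+\eta a,\,-a,\,\lambda+a\nu)\\
&\xrightarrow{\ T^\eta_{-\eta\nu}\ }\cC(b+\eta a,\,\eta b,\,\lambda-\eta b\nu)
\xrightarrow{\ S^\pm\ }\cC(\pm\eta b,\,\mp(b+\eta a),\,\lambda-\eta b\nu)\\
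&\xrightarrow{\ T^\eta_{\pm\nu}\ }\cC(\pm\eta b,\,\mp\eta a,\,\lambda).
\end{align*}
The functors $T$ are the equivalences (\ref{T}). The two functors $S$ are needed at the levels $\kappa+\eta$ and $\kappa/(1+\eta\kappa)$. Since $a$ and $b$ are nonzero, each exists for $\nu$ in a dense open subset of $\ft$. So we can choose $\nu$ for which both exist. We obtain equivalences with both required targets.

Their kernels are supported on $M_0\times_{B_0}M_0$. On a smooth fibre, write $L$ for a line bundle of class $\eta\theta$, and $\mathcal P$ for the Poincar\'e bundle. Up to algebraic equivalence, the reduced kernel is
$$L(x)L(z)\otimes\int_yL(y)\,\mathcal P(x\pm z,y)^{\pm1}.$$
Since $\theta$ is principal, the integral is a shifted line bundle of the same class as $L(x\pm z)^{-1}$. So the reduced kernel has class $\pm\wp$.
\end{proof}

\begin{Thm}\label{micro}
For every $\kappa\in\C^*$, every $\lambda\in\ft$ and either sign, there is a Fourier transform
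$$\cC(\kappa,\lambda)\simeq\cC(-1/\kappa,\pm\lambda/\kappa).$$
\end{Thm}

\begin{proof}
If $\kappa$ is irrational, so are $\kappa+1$ and $\kappa/(1+\kappa)$. The claim then follows from Proposition \ref{generic} and Lemma \ref{triangle}.

Let $\kappa=b/a$ be rational, in lowest terms, and call $|a|+|b|$ its height. Proposition \ref{generic} for $\C^*\times\ft$ shows that, at all but finitely many levels, the good exponents contain a dense open set. In particular this holds at all rational levels of sufficiently large height. If $\eta$ is the sign of $\kappa$, then both $\kappa+\eta$ and $\kappa/(1+\eta\kappa)$ have greater height than $\kappa$. So Lemma \ref{triangle} proves the claim by descending induction on the height.
\end{proof}

\section{Twisted $D$-modules on the stack of parabolic bundles}\label{dmod}

\subsection{}
For $\lambda\in\C^{nm}$, let $D_{\kappa,\lambda}(\Bun)$ be the cocomplete derived category of $D$-modules twisted by $K_{\Bun}^{1/2}\otimes\cL^\kappa\otimes\cO(\lambda)$. For $\lambda\in\ft$, define $D_{\kappa,\lambda}(\fX)$ in the same way.

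\begin{Def}
The pair $(\kappa,\lambda)$ is {\it non-resonant} if
$$\sum_{x\in D}\sum_{i\in I_x}\lambda_{x,i}\notin\tfrac12(\Z+\kappa\Z)$$
for every $0<k<n$ and every choice of $k$-element subsets $I_x\subset\{1,\dots,n\}$.
\end{Def}

For $\kappa\ne0$ this condition is preserved by $(\kappa,\lambda)\mapsto(-1/\kappa,\lambda/\kappa)$. The principle behind the next lemma is due to McGerty and Nevins [MN]. We give a direct proof.

\begin{Lem}\label{unstable}
Let $c=(\kappa,\lambda)$ be non-resonant, with $\lambda\in\ft$. A coherent twisted $D$-module on $\fX$ whose singular support does not meet $M_0$ is zero.
\end{Lem}

\begin{proof}
Suppose that the singular support $\Gamma$ is non-empty. Choose a minimal Harder--Narasimhan polygon among its points. The points with this polygon form an open subset of $\Gamma$. Since $\Gamma$ is closed, this subset contains a split Higgs bundle $z=E_1\oplus E_2$, where $E_1$ is the first step of the filtration.

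Take a presentation $[U/H]$ as in section \ref{mic} of an open substack containing the bundle underlying $z$. Let $\mu$ be the moment map on $T^*U$. Lift $z$ to a point of $\mu^{-1}(0)$ fixed by the cocharacter $\beta$ of $H$ that comes from rescaling $E_1$. Up to sign, $c(\beta)$ lies in $\sum_x\sum_{I_x}\lambda_{x,i}+\frac12\kappa\Z$, where the sets $I_x$ record the position of $E_1$. We will show that $c(\beta)\in\frac12\Z$, which is a contradiction.

Complete at $z$. We get a ring $R$ of formal functions, its quantization $R_\hbar$, and a nonzero flat module $F$, the completed Rees module of a good filtration. The quantum moment map acts on $F$ by
$$\hat\mu(\xi)=\hbar\,(\mathrm{Lie}_\xi+c(\xi)).$$
From now on, weights are taken with respect to $\beta$. Let $V$ be the zero locus of the functions of positive weight. Choose the sign of $\beta$ so that $V$ contains the Higgs bundles with a subobject deforming $E_1$ and a basis adapted to it. Let $\fn\subset\mathfrak h$ be the part of negative weight, and $\hat N$ its formal group.

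The Harder--Narasimhan filtration extends along any arc in $\Gamma$ through $z$, because the polygon is constant. Therefore $\Gamma\subset\hat N\cdot V$. The stabilizer of $z$ in $\fn$ is $\Hom(E_1,E_2)=0$, so $\hat N$ acts freely. By the formal Poincar\'e lemma, taking $\fn$-invariants is exact on the modules in question, and $F/\hbar=\cO(\hat N)\mathbin{\hat\otimes}(F^\fn/\hbar)$.

Choose homogeneous coordinates in $R^\fn$, and let $x_i$ be those of positive weight. They cut out $\hat N\cdot V$, so they act nilpotently on $F/\hbar$. Hence the weights of $F^\fn$ are bounded above. Choose $f\in F^\fn$ of highest weight, with $f\notin\hbar F$.

Let $p_k$ be the list consisting of the $x_i$ and of the $\mu(\xi)$, for $\xi$ in a homogeneous basis of $\fn$. Let $w_k\neq0$ be their weights. The differentials $dp_k$ are independent at $z$, and $\{p_k,p_l\}(z)=0$. The vector $f$ is killed by homogeneous lifts $\hat p_k\in R_\hbar$, namely by invariant lifts of the $x_i$ and by the $\hat\mu(\xi)$.

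The function $\mu(\beta)$ vanishes on the fixed locus, and therefore on $V$. It is $\hat N$-invariant on the zero locus of $\mu(\fn)$. So it vanishes where all $p_k$ do, and we can write $\mu(\beta)=\sum a_kp_k$ with $a_k$ of weight $-w_k$. Taking linear terms in $\{\mu(\beta),p_k\}=\pm w_kp_k$ gives $\{a_k,p_k\}(z)=\pm w_k$.

For half-densities, the product in $R_\hbar/\hbar^2$ is $ab+\frac\hbar2\{a,b\}$, and $\hat\mu(\beta)$ equals its symbol. Since $a_k(z)=p_k(z)=0$, we get
$$\hat\mu(\beta)=\sum\hat a_k\hat p_k+\hbar r,\qquad r(z)=\pm\tfrac12\sum w_k.$$
Applying this to $f$, and cancelling $\hbar$, shows that $\mathrm{wt}(f)+c(\beta)-r$ kills $f$. So this element is not a unit, and $c(\beta)=r(z)-\mathrm{wt}(f)\in\frac12\Z$.
\end{proof}

\begin{Prop}\label{compare}
Let $(\kappa,\lambda)$ be non-resonant, with $\lambda\in\ft$. Then microlocalization identifies $D_{\kappa,\lambda}(\fX)$ with the ind-completion of $\cC(\kappa,\lambda)$.
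\end{Prop}

\begin{proof}
By Lemma \ref{unstable}, no nonzero module is supported outside $\fU$. So we may replace $\fX$ by $\fU$. Coherent modules on $\fU$ extend to coherent modules on $\fX$. Hence the same lemma shows that the exact functor $\ml$, from coherent $D$-modules to coherent $\cW_c$-modules modulo $\hbar$-torsion, is faithful.

For a vector bundle $V$ on $\fU$, let $\ind V$ be the induced twisted $D$-module. These objects are compact generators, and $R\Hom(\ind V,F)=R\Gamma(\fU,V^\vee\otimes F)$; see [DG]. By Lemma \ref{good}, $\ind V$ lies in the abelian category, and its associated graded is the pullback of $V$ to $T^*\fU$. Every coherent $D$-module is a quotient of some $\ind V$. Every coherent $\cW_c$-module is a quotient of some $\ml(\ind V)$, by Serre's theorems for the ample class $u$.

Modulo $\hbar^k$, the Rees module of $V^\vee\otimes\ind V'$ is a successive extension of vector bundles on $T^*\fU$. By Lemma \ref{good}, its sections on $T^*\fU$ and on $M_0$ agree. Its degrees are bounded below, so passing to the limit gives
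$$\Hom(\ind V,\ind V')=\Hom(\ml\ind V,\ml\ind V').$$
Thus $\ml$ is essentially surjective.

To see that it is full, take $\psi:\ml F\to\ml F'$, and surjections $\ind V\to F$ and $\ind V'\to F'$. Cover the fibre product of $\ml\ind V$ and $\ml\ind V'$ over $\ml F'$ by some $\ml\ind V''$. The two projections come from maps of $D$-modules. By faithfulness, the resulting map $\ind V''\to F$ is surjective, and $\ind V''\to F'$ factors through it. This lifts $\psi$. So $\ml$ is an equivalence of abelian categories.

Any class in $H^i(\fU,V^\vee\otimes F)$ with $i>0$ is killed by a surjection of vector bundles $V'\to V$. Hence the bounded derived category of coherent $D$-modules embeds fully faithfully in $D_{\kappa,\lambda}(\fU)$. Since $M_0$ is smooth, this abelian category has finite homological dimension. So its bounded derived category is the thick closure of the $\ind V$, which is the category of compact objects.
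\end{proof}

\subsection{}
We can now prove the duality for the whole stack.

\begin{Thm}\label{main}
Let $\kappa\in\C^*$ and $\lambda\in\C^{nm}$, and suppose that $(\kappa,\lambda)$ is non-resonant. Then there is an equivalence of DG categories
$$D_{\kappa,\lambda}(\Bun)\simeq D_{-1/\kappa,\,\lambda/\kappa}(\Bun).$$
It takes the component of degree $\delta$ and central weight $w$ to the component of degree $-w$ and central weight $\delta$.
\end{Thm}

\begin{proof}
On $\Bun^\delta$ the scalars act on the twisting with weight $w=|\lambda|-\kappa\delta$. The category on this component is zero unless $w\in\Z$. The equation $|\lambda|=w+\kappa\delta$ is equivalent to
$$|\lambda/\kappa|=\delta+(-1/\kappa)(-w).$$
So $(\delta,w)\mapsto(-w,\delta)$ matches the components allowed on the two sides.

Fix a basis vector $\varepsilon\in\Z^{nm}$, attached to a point $x$. Tensoring with the corresponding line changes $\lambda$ by $\varepsilon$. The Hecke modification $E\mapsto E_x^1$ is an isomorphism $\Bun^\delta\simeq\Bun^{\delta-1}$. It permutes the lines at $x$ cyclically and pulls $\cL$ back to $\cL\otimes\ell_{x,1}$. The intertwining functors of [BB] are equivariant derived equivalences on the flag variety. They identify the categories for exponents that differ by an element of $W$. Combining these three operations, we get
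$$D_{\kappa,\lambda}(\Bun^\delta)\simeq D_{\kappa,\lambda_0}(\Bun^0)=D_{\kappa,\lambda_0}(\fX)\otimes D(B\Gm),\qquad\lambda_0=\lambda-(w+\kappa\delta)\varepsilon\in\ft.$$
The same reduction, applied to $D_{-1/\kappa,\lambda/\kappa}(\Bun^{-w})$, leads to the exponent $\lambda_0/\kappa$. Both $(\kappa,\lambda_0)$ and $(-1/\kappa,\lambda_0/\kappa)$ are non-resonant. It remains to apply Proposition \ref{compare} and Theorem \ref{micro}.
\end{proof}

As an application, every rational level reduces to the critical one.

\begin{Cor}
Let $\kappa=p/q$ in lowest terms, with $q>0$, and let $\lambda\in\ft$. There is $\nu\in\frac12\ft_\Z$ such that $\cC(\kappa,\lambda)\simeq\cC(0,q\lambda+\nu)$. If $(\kappa,\lambda)$ is non-resonant, then also
$$D_{p/q,\lambda}(\fX)\simeq D_{0,\,q\lambda+\nu}(\fX).$$
\end{Cor}

\begin{proof}
Run the Euclidean algorithm on the first two arguments of $\cC(q,p,q\lambda)$, using (\ref{T}) and Theorem \ref{micro}. Since both signs are available, we can end at $(1,0)$. The last argument changes by an element of $\frac12\ft_\Z$. As $\Z+\kappa\Z=q^{-1}\Z$, non-resonance of $(\kappa,\lambda)$ implies that of $(0,q\lambda+\nu)$. So Proposition \ref{compare} applies on both sides.
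\end{proof}

\bigskip
\noindent{\bf References}
\medskip

{\small\parindent=0pt\parskip=2pt

[A1] D.~Arinkin, {\it Fourier transform for quantized completely integrable systems}, Ph.D. thesis, Harvard University, 2002.

[A2] D.~Arinkin, {\it Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).

[ABP] D.~Arinkin, J.~Block, T.~Pantev, {\it $*$-Quantizations of Fourier--Mukai transforms}, Geom. Funct. Anal. 23 (2013).

[Ba] V.~Baranovsky, {\it Chern classes of quantizable coisotropic bundles}, arXiv:2104.00810.

[BG] V.~Baranovsky, V.~Ginzburg, {\it Chern character of quantizable sheaves}, preprint.

[BGKP] V.~Baranovsky, V.~Ginzburg, D.~Kaledin, J.~Pecharich, {\it Quantization of line bundles on Lagrangian subvarieties}, Selecta Math. 22 (2016).

[BGP] V.~Baranovsky, V.~Ginzburg, J.~Pecharich, {\it Deformation of line bundles on coisotropic subvarieties}, preprint.

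[BB] A.~Beilinson, J.~Bernstein, {\it A generalization of Casselman's submodule theorem}, Progr. Math. 40, Birkh\"auser, 1983.

[BK] R.~Bezrukavnikov, D.~Kaledin, {\it Fedosov quantization in algebraic context}, Mosc. Math. J. 4 (2004).

[BNT] P.~Bressler, R.~Nest, B.~Tsygan, {\it Riemann--Roch theorems via deformation quantization I, II}, Adv. Math. 167 (2002).

[DDP] D.-E.~Diaconescu, R.~Donagi, T.~Pantev, {\it BPS states, torus links and wild character varieties}, Comm. Math. Phys. 359 (2018).

[DG] V.~Drinfeld, D.~Gaitsgory, {\it On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).

[E] E.~Esteves, {\it Compactifying the relative Jacobian over families of reduced curves}, Trans. Amer. Math. Soc. 353 (2001).

[FG] E.~Frenkel, D.~Gaiotto, {\it Quantum Langlands dualities of boundary conditions, D-modules, and conformal blocks}, arXiv:1805.00203.

[Gi] V.~Ginzburg, {\it The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).

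[GR] D.~Gaitsgory, S.~Raskin, {\it Proof of the geometric Langlands conjecture I}, arXiv:2405.03599, and its sequels II--V.

[GW] S.~Gukov, E.~Witten, {\it Gauge theory, ramification, and the geometric Langlands program}, Current Developments in Mathematics 2006.

[KS] M.~Kashiwara, P.~Schapira, {\it Deformation quantization modules}, Ast\'erisque 345 (2012).

[KV] M.~Kashiwara, K.~Vilonen, {\it Microdifferential systems and the codimension-three conjecture}, Ann. of Math. 180 (2014).

[LL] J.~C.~Lee, S.~Lee, {\it Generators for the cohomology of the moduli space of irregular parabolic Higgs bundles}, arXiv:2402.05380.

[M] S.~Mukai, {\it Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).

[MN] K.~McGerty, T.~Nevins, {\it Morse decomposition for D-module categories on stacks}, preprint, 2014.

[MRV1] M.~Melo, A.~Rapagnetta, F.~Viviani, {\it Fine compactified Jacobians of reduced curves}, Trans. Amer. Math. Soc. 369 (2017).

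[MRV2] M.~Melo, A.~Rapagnetta, F.~Viviani, {\it Fourier--Mukai and autoduality for compactified Jacobians II}, Geom. Topol. 23 (2019).

[O] OpenAI, {\it Global quantum geometric Langlands at irrational level}, preprint, October 2026, github.com/openai/math.

[PR] A.~Polishchuk, M.~Rothstein, {\it Fourier transform for D-algebras}, arXiv:math/9901009.

[SGA2] A.~Grothendieck, {\it Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

[Sh] S.~Shen, {\it Tamely ramified geometric Langlands correspondence in positive characteristic}, arXiv:1810.12491.

[St] A.~Stoyanovsky, {\it Quantum Langlands duality and conformal field theory}, preprint, 2006.

[T1] Y.~Toda, {\it Deformations and Fourier--Mukai transforms}, J. Differential Geom. 81 (2009).

[T2] Y.~Toda, {\it The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus}, arXiv:2606.28878.

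[Tr] R.~Travkin, {\it Quantum geometric Langlands correspondence in positive characteristic: the $GL_N$ case}, arXiv:1110.5707.

[Y] K.~Yokogawa, {\it Compactification of moduli of parabolic sheaves and moduli of parabolic Higgs sheaves}, J. Math. Kyoto Univ. 33 (1993).

}

\end{document}
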